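\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Isotopes of Albert algebras and $R$-triviality of groups of type $F_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every simple algebraic group of type $F_4$ is $R$-trivial. Consequently such a group is retract rational and satisfies weak approximation. There is no restriction on the field or on its characteristic.

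This is deduced from a classification theorem: two isotopic Albert algebras with the same invariants $f_3$ and $f_5$ are isomorphic. In particular, Serre's problem on the invariants of Albert algebras is reduced to the corresponding problem up to isotopy.

The two algebras are realized as fibres of one $F_4$-torsor over the projective line. The torsor is built from a rational curve on the variety of embeddings of a cubic field into an auxiliary reduced Albert algebra. We show that this variety is rational.
\end{abstract}

\section{Main results}\label{s:main}

Let $G$ be a connected linear algebraic group over a field $k$. An element $g\in G(k)$ is \emph{$R$-trivial} if there is a rational map $\Aff^1_k\dashrightarrow G$, defined at $0$ and $1$, which takes the values $1$ and $g$ there. The group $G$ is \emph{$R$-trivial} if all elements of $G(K)$ are $R$-trivial for every field extension $K/k$. Our principal result is the following.

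\begin{thm}\label{t:R}
Every simple algebraic group of type $F_4$ over a field is $R$-trivial.
\end{thm}

Such a group is the automorphism group of an Albert algebra $A$. The question of its $R$-triviality is recorded as open in \cite{ACP2}. It was answered for first Tits constructions by Alsaody, Chernousov and Pianzola \cite{ACP2} and by Thakur \cite{Th2}. Thakur \cite{Th3} also showed that every $A$ has \emph{some} isotope with an $R$-trivial automorphism group.

\begin{cor}\label{c:retract}
Let $G$ be a simple group of type $F_4$ over a field $k$. Then $G$ is retract $k$-rational. For any finite set $\Sigma$ of pairwise independent nontrivial valuations of $k$, the group $G(k)$ is dense in $\prod_{v\in\Sigma}G(k_v)$.
\end{cor}

Let $A$ be an Albert algebra over a field $F$, with trace $T$, quadratic trace $S$ and cubic norm $N$. Consider the quadratic form
\begin{equation}\label{e:q}
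q_A(\alpha,x)=\alpha^2+\alpha T(x)+S(x)\qquad\text{on } F\oplus A .
\end{equation}
It is a variant of the trace form which is nonsingular in every characteristic. Two Albert algebras are \emph{isotopic} if their cubic norms are similar. Theorem \ref{t:R} follows from the $R$-triviality of the structure group of $A$, proved in \cite{ACP1} and \cite{Th1}, together with the next result.

\begin{thm}\label{t:iso}
Let $A$ and $B$ be isotopic Albert algebras over a field. If $q_A\cong q_B$, then $A\cong B$.
\end{thm}

\begin{cor}\label{c:iso}
Let $A$ and $B$ be isotopic Albert algebras over a field. Each of the following conditions implies that $A\cong B$:
\begin{itemize}
\item[\rm(i)] $A$ and $B$ have the same invariants $f_3$ and $f_5$;
\item[\rm(ii)] $A$ and $B$ become isomorphic over an extension of odd degree.
\end{itemize}
\end{cor}

Serre \cite{Se} asked whether the invariants $f_3,f_5,g_3$ determine an Albert algebra up to isomorphism; see \cite{GPR} for the history. We do not answer that question. By Corollary \ref{c:iso}, it is equivalent to asking whether they determine the algebra up to isotopy. Nor do we decide whether groups of type $F_4$ are rational.

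The geometric input for Theorem \ref{t:iso} is the following statement.

\begin{thm}[Geometric]\label{t:geom}
Let $J$ be an Albert algebra over a field $F$ and let $L/F$ be a separable cubic field extension. If the scheme $\Emb(L,J)$ of embeddings of $L$ into $J$ has an $F$-point, then it is a smooth $F$-rational variety of dimension $24$.
\end{thm}

The orbits on the rational points of this scheme were studied by Garibaldi and Petersson \cite{GP}. Its three-dimensional analogue, with symmetric $3\times3$ matrices in place of $J$, is an open subset of one of the Fano threefolds whose forms are treated by Kuznetsov and Prokhorov \cite{KP}.

We apply Theorem \ref{t:geom} to an auxiliary reduced algebra $J$ having the same quadratic invariants as $A$. A rational curve on $\Emb(L,J)$ gives a one-parameter family of isotopes of $A$ on which the form \eqref{e:q} is constant. Such a family can degenerate only where $A$ becomes reduced, and there the form \eqref{e:q} determines the algebra. So the family extends to the projective line, and its rational fibres are isomorphic. This use of torsors on the line goes back to Raghunathan and Ramanathan \cite{RR} and is familiar from work on the Grothendieck--Serre conjecture; see \cite{Gi} and \cite{CF}.

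Section \ref{s:albert} lists the known facts that we use. Section \ref{s:pairs} attaches a ten-dimensional quadratic form to a cubic subfield and states two propositions about it. These are proved in Sections \ref{s:exist} and \ref{s:line}. Theorem \ref{t:iso} is proved in Section \ref{s:iso}, and Theorem \ref{t:R} in Section \ref{s:R}. The proof of Theorem \ref{t:geom} occupies the Appendix.

\section{Albert algebras}\label{s:albert}

Our general references are \cite{GPR} for Albert algebras and \cite{EKM} for quadratic forms. Both allow arbitrary characteristic.

A quadratic form is called nonsingular if its polar form is nondegenerate, and $\HH$ denotes the hyperbolic plane. We write $I_q(F)$ for the Witt group of even-dimensional nonsingular forms, $I(F)$ for the fundamental ideal of the bilinear Witt ring, and $I^m_q(F)=I(F)^{m-1}I_q(F)$. We use Witt cancellation and two further standard facts. The nonzero values of a Pfister form are exactly its similarity factors. A form of dimension less than $2^m$ whose class lies in $I^m_q(F)$ is hyperbolic (the Hauptsatz).

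Let $A$ be an Albert algebra over $F$. Its adjoint map is denoted by $x\mapsto x^\#$, and $x\times y=(x+y)^\#-x^\#-y^\#$. One has $S(x)=T(x^\#)$ and $x^{\#\#}=N(x)x$. The bilinear trace is written $T(x,y)$. A \emph{primitive idempotent} is an element $c$ with $c^\#=0$ and $T(c)=1$. It defines a Peirce decomposition
$$A=Fc\oplus A_1(c)\oplus A_0(c)$$
with summands of dimensions $1,16,10$. A \emph{frame} is a triple of orthogonal primitive idempotents with sum $1$. The algebra is \emph{reduced} if it has a frame.

For $e\in A$ with $N(e)\ne0$ we denote by $A_e$ the Albert algebra on the same vector space with unit $e$ and norm $N/N(e)$. In the usual notation this is the isotope $A^{(e^{-1})}$. Its quadratic trace is
\begin{equation}\label{e:Se}
S_e(x)=T(e,x^\#)/N(e).
\end{equation}
A norm similarity taking $e$ to $e'$ is an isomorphism $A_e\to A_{e'}$. In particular $A_{\lambda e}\cong A_e$ for $\lambda\in F^\times$. Every algebra isotopic to $A$ is isomorphic to some $A_e$, and $(A_{e'})_e=A_e$.

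\medskip
\noindent{\bf (A1)} An Albert algebra is reduced if and only if its norm is isotropic; otherwise it is a division algebra, and $F$ is infinite. Given a frame of a reduced algebra $J$, there is an isomorphism $J\cong H_3(C,\Gamma)$ taking it to the diagonal frame $(e_1,e_2,e_3)$. Here $\Gamma=\operatorname{diag}(\gamma_1,\gamma_2,\gamma_3)$ and $C$ is an octonion algebra whose isomorphism class depends only on $J$. We call its norm $n_C$ the \emph{coordinate norm} of $J$. For $x=\sum(\alpha_ie_i+a_i[jl])$, with $(ijl)$ running over the cyclic permutations of $(123)$,
\begin{equation}\label{e:adj}
x^\#=\sum\Big(\big(\alpha_j\alpha_l-\gamma_j\gamma_l\,n_C(a_i)\big)e_i+\big(\gamma_i\,\overline{a_ja_l}-\alpha_ia_i\big)[jl]\Big).
\end{equation}

\medskip
\noindent{\bf (A2)} The isomorphism class of $J=H_3(C,\Gamma)$ is determined by the isometry class of
$$Q_J=\langle\gamma_2\gamma_3,\gamma_3\gamma_1,\gamma_1\gamma_2\rangle\otimes n_C .$$
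This is Springer's theorem, extended to all characteristics in \cite{Se} and \cite{Pe}. The invariants $f_3(J)$ and $f_5(J)$ correspond to the Pfister forms $n_C$ and $n_C\perp Q_J$.

\medskip
\noindent{\bf (A3)} For every Albert algebra $A$ over $F$ there is a $3$-fold Pfister form $\phi$ over $F$ such that $\phi_E$ is the coordinate norm of $A\otimes E$ for each extension $E/F$ over which $A$ is reduced. This is due to Serre and Rost; for arbitrary characteristic see \cite{PR}.

\medskip
\noindent{\bf (A4)} The group $\Aut(A)$ is smooth and simple of type $F_4$, and every simple group of type $F_4$ arises in this way. Over an algebraically closed field it is transitive on frames, with stabilizers of type $D_4$ and dimension $28$. The group $\Str(A)$ of norm similarities is connected reductive and is geometrically transitive on $\{N\neq0\}$. Over an infinite field, the rational points of any connected reductive group are Zariski dense.

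\medskip
\noindent{\bf (A5)} The group $\Str(A)$ is $R$-trivial, for every Albert algebra over every field \cite{ACP1}, \cite{Th1}.

\medskip
\noindent{\bf (A6)} If $G$ is a reductive group over a field $F$, the fibres of a $G$-torsor over $\Pro^1_F$ at any two $F$-points are isomorphic \cite{Gi}; see also \cite{CF}.

\medskip
The identity
$$\alpha^2+\alpha\sum\alpha_i+\sum_{i<j}\alpha_i\alpha_j=(\alpha+\alpha_1)(\alpha+\alpha_2)+\alpha_3(\alpha+\alpha_1+\alpha_2)$$
and formula \eqref{e:adj} show that for a reduced algebra $J$
\begin{equation}\label{e:qred}
q_J\cong 2\HH\perp -Q_J .
\end{equation}
So $q_A$ is nonsingular for every $A$. Witt cancellation and (A2) give the following.

\begin{lem}\label{l:red}
Reduced Albert algebras $J,J'$ with $q_J\cong q_{J'}$ are isomorphic.
\end{lem}

\section{Cubic pairs}\label{s:pairs}

In Sections \ref{s:pairs}--\ref{s:line}, $L/F$ is a separable cubic field extension. For $a\in L^\times$ we put $a^\#=N_{L/F}(a)/a$. We write $\tr$ for the transfer of forms along the trace of $L/F$. An \emph{embedding} of $L$ into an Albert algebra is a linear map preserving the unit, the trace and the adjoint.

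\begin{defn}
A \emph{cubic pair} is a pair $(A,\iota)$, where $A$ is an Albert algebra over $F$ and $\iota:L\to A$ is an embedding. Write $L\otimes_FL=L\times\Delta$, with $\Delta$ quadratic \'etale over $L$. The image $c$ of $(1,0)$ under $\iota\otimes L$ is a primitive idempotent of $A\otimes L$. The \emph{Peirce form} of the pair is the ten-dimensional quadratic form over $L$
$$p(A,\iota)=S|_{(A\otimes L)_0(c)} .$$
\end{defn}

\begin{constr}\label{con:iso}
Let $(A,\iota)$ be a cubic pair and $a\in L^\times$. We abbreviate $A_{\iota(a)}$ to $A_a$. The map $\iota_a(\ell)=\iota(a\ell)$ is an embedding of $L$ into $A_a$. This gives a new cubic pair $(A_a,\iota_a)$.
\end{constr}

\begin{lem}\label{l:peirce}
Let $(A,\iota)$ be a cubic pair.
\begin{itemize}
\item[\rm(a)] The algebra $A\otimes L$ is reduced. If $\psi$ is its coordinate norm, then $p(A,\iota)\cong\HH\perp\gamma\psi$ for some $\gamma\in L^\times$.
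\item[\rm(b)] The class $[q_A]-[\tr p(A,\iota)]\in I_q(F)$ depends only on $L$. In particular, cubic pairs with isometric Peirce forms have isometric forms \eqref{e:q}.
\item[\rm(c)] $p(A_a,\iota_a)\cong a^\#\cdot p(A,\iota)$ for every $a\in L^\times$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The form $S$ is nonsingular on $(A\otimes L)_1(c)$. For $y$ in that space, $N(y)=0$ and $y^\#\in(A\otimes L)_0(c)$. These assertions can be checked over an algebraic closure with $c=e_1$, using \eqref{e:adj}. Choose $y$ with $S(y)\ne0$. Then $c'=y^\#/S(y)$ is a primitive idempotent orthogonal to $c$, so $(c,c',1-c-c')$ is a frame. Apply (A1) to this frame. Formula \eqref{e:adj} gives $p(A,\iota)\cong\HH\perp-\gamma_2\gamma_3\psi$.

Over a separable closure $F_s$ we may identify $\iota(L)\otimes F_s$ with the diagonal of the split algebra. Let $V_1,V_2,V_3$ be the off-diagonal spaces, so that the Peirce $0$-space of $e_i$ is
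$$P_i=(F_se_j\oplus F_se_l)\perp V_i .$$
The forms $S|_{P_i}$ are the scalar extensions of $p(A,\iota)$ along the three embeddings $L\to F_s$.

(b) Let $V\subset A$ be the orthogonal complement of $\iota(L)$ for the bilinear trace. Then $V\otimes F_s=V_1\oplus V_2\oplus V_3$. We have $q_A=q_L\perp S|_V$, where $q_L$ is the restriction to $F\oplus\iota(L)$ and depends only on $L$. The form $(\tr p(A,\iota))\otimes F_s$ is the orthogonal sum of the $S|_{P_i}$. The displayed decompositions are compatible with the Galois action, and hence
$$\tr p(A,\iota)\cong\tr(N_{\Delta/L})\perp S|_V .$$
This proves (b).

(c) Write $\iota(a)=\sum\lambda_ie_i$. The frame defined by $\iota_a$ is $(\lambda_ie_i)_i$, and its Peirce $0$-spaces in the isotope are again the $P_i$. For $x\in P_i$ one has $x^\#=S(x)e_i$. So \eqref{e:Se} gives $S_{\iota(a)}(x)=S(x)/\lambda_j\lambda_l$. Thus the new Peirce form is $(a^\#)^{-1}p(A,\iota)$, which is isometric to $a^\#p(A,\iota)$.
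\end{proof}

Let $\phi$ be a $3$-fold Pfister form over $F$. We say that a cubic pair $(A,\iota)$ is \emph{of type} $\phi$ if the coordinate norm of $A\otimes L$ is $\phi_L$. By (A3) every pair has a type. The type does not depend on $\iota$. By Lemma \ref{l:peirce}(a),(c) it is preserved by Construction \ref{con:iso}, since similar Pfister forms are isometric.

The next two propositions say that every Peirce form of the given type comes from an algebra $A_a$, and that this algebra is unique up to isomorphism.

\begin{prop}\label{p:exist}
Let $(A,\iota)$ and $(A',\iota')$ be cubic pairs of the same type $\phi$. Then there is $a\in L^\times$ with $p(A_a,\iota_a)\cong p(A',\iota')$.
\end{prop}

\begin{prop}\label{p:unique}
Let $(A,\iota)$ be a cubic pair and $a,b\in L^\times$. If $p(A_a,\iota_a)\cong p(A_b,\iota_b)$, then $A_a\cong A_b$.
\end{prop}

\section{Proof of Proposition \ref{p:exist}}\label{s:exist}

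\begin{lem}\label{l:det}
Let $\phi$ be a $3$-fold Pfister form over $F$ and let $\gamma,\gamma'\in L^\times$. Suppose that the image of
$$[\tr(\gamma\phi_L)]-[\tr(\gamma'\phi_L)]\in I_q(F)$$
in $I_q(L)$ lies in $I^5_q(L)$. Then $N_{L/F}(\gamma/\gamma')$ is a similarity factor of $\phi_L$.
\end{lem}

\begin{proof}
Put $d=N_{L/F}(\gamma/\gamma')$. The three-dimensional bilinear forms $\beta=\tr\langle\gamma\rangle$ and $\beta'=\tr\langle\gamma'\rangle$ have determinants whose ratio is $d$ modulo squares. Therefore
$$[\beta]-[\beta']\equiv[\langle1,-d\rangle]\pmod{I(F)^2}.$$
By Frobenius reciprocity the class in the statement is $([\beta]-[\beta'])[\phi]$. Since $I(L)^2[\phi_L]\subset I^5_q(L)$, the class of $\langle1,-d\rangle\otimes\phi_L$ lies in $I^5_q(L)$. This form has dimension $16$, so it is hyperbolic by the Hauptsatz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exist}]
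Write $p(A,\iota)\cong\HH\perp\gamma\phi_L$ and $p(A',\iota')\cong\HH\perp\gamma'\phi_L$. By Lemma \ref{l:peirce}(b),
$$[\tr(\gamma\phi_L)]-[\tr(\gamma'\phi_L)]=[q_A]-[q_{A'}].$$
Over $L$ both algebras are reduced with coordinate norm $\phi_L$. By \eqref{e:qred} the right hand side becomes $([\delta']-[\delta])[\phi_L]$, where $\delta$ and $\delta'$ are three-dimensional bilinear forms of square determinant. Their difference lies in $I(L)^2$, so Lemma \ref{l:det} applies.

Put $a=\gamma/\gamma'$. Then $N_{L/F}(a)$ is a similarity factor of $\phi_L$, and
$$a^\#\gamma\phi_L=N_{L/F}(a)\gamma'\phi_L\cong\gamma'\phi_L .$$
Lemma \ref{l:peirce}(c) finishes the proof.
\end{proof}

\section{Isotopes over the projective line}\label{s:line}

For $i=0,1$ put $\mathcal O_i=F[[t-i]]$ and $F_i=F((t-i))$. An Albert algebra over $\mathcal O_i$ is isomorphic to the scalar extension of its closed fibre. This follows from Hensel's lemma, because the scheme of isomorphisms between the two is smooth. The same holds for nonsingular quadratic forms over $L[[t-i]]$.

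\begin{prop}\label{p:line}
Let $A,B_0,B_1$ be Albert algebras over $F$. Let $e\in A\otimes F(t)$ have nonzero norm, and put $\mathcal B=(A\otimes F(t))_e$. Suppose that
\begin{itemize}
\item[\rm(i)] $q_{\mathcal B}\cong q_A\otimes F(t)$;
\item[\rm(ii)] $\mathcal B\otimes F_i\cong B_i\otimes F_i$ for $i=0,1$.
\end{itemize}
Then $B_0\cong B_1$.
\end{prop}

\begin{proof}
Let $x$ be a closed point of $\Pro^1_F$. Let $\mathcal O$ be its completed local ring, with residue field $\kappa$ and fraction field $E$. We show that $\mathcal B\otimes E$ comes from an Albert algebra over $\mathcal O$.

Suppose that $A\otimes\kappa$ is a division algebra. Multiplying $e$ by a scalar from $E^\times$, we may assume that $e$ lies in $A\otimes\mathcal O$ and has nonzero reduction. The norm of $A\otimes\kappa$ is anisotropic, so $N(e)$ is a unit. Then $(A\otimes\mathcal O)_e$ is the required algebra.

Suppose that $A\otimes\kappa$ is reduced, with a frame $(e_1,e_2,e_3)$. Then $e_1+e_2$ is a zero of the norm at which the differential $T(e_3,\cdot)$ is nonzero. By Hensel's lemma the norm is isotropic over $E$. Hence $A\otimes E$ and its isotope $\mathcal B\otimes E$ are both reduced. They are isomorphic by (i) and Lemma \ref{l:red}. So $A\otimes\mathcal O$ is the required algebra.

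Now choose a nonempty open set $U\subset\Pro^1_F\setminus\{0,1\}$ on which $e$ is regular and $N(e)$ is invertible. Over $U$ we have the Albert algebra $(A\otimes\mathcal O_U)_e$. At the point $i=0,1$ take the model $B_i\otimes\mathcal O_i$ supplied by (ii). At each of the remaining points outside $U$ take a model found above.

These local lattices define a vector bundle on $\Pro^1_F$ with generic fibre $\mathcal B$. The unit, the adjoint and the norm extend to it and make it an Albert algebra over $\Pro^1_F$, since this can be checked over the completed local rings. The corresponding $\Aut(A)$-torsor has isomorphic fibres at $0$ and $1$ by (A6). Thus $B_0\cong B_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unique}]
Let $\phi$ be the type of the pair. Replacing $(A,\iota)$ by $(A_b,\iota_b)$ and $a$ by $a/b$, we may assume that $b=1$. By Lemma \ref{l:peirce}(a),(c) and Witt cancellation, $a^\#$ is a similarity factor of $\phi_L$. So there are $y_0,y_1\in L^8$ with $\phi(y_0)=1$ and $\phi(y_1)=a^\#$. Put
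$$u(t)=\phi\big((1-t)y_0+ty_1\big)\in L[t],\qquad a(t)=u(t)^\#\in L[t].$$
Then $a(0)=1$ and $a(1)=a^{\#\#}=N_{L/F}(a)\,a$.

We now work with the extension $L(t)/F(t)$. The element $u(t)$ is a similarity factor of $\phi_{L(t)}$. By Lemma \ref{l:det}, with $\gamma=u(t)$ and $\gamma'=1$, so is its norm. Hence
$$a(t)^\#=N_{L(t)/F(t)}(u(t))\,u(t)$$
is a similarity factor as well. By Lemma \ref{l:peirce}, the algebra $\mathcal B=(A\otimes F(t))_{a(t)}$ satisfies condition (i) of Proposition \ref{p:line}.

The element $a(t)$ is invertible over $\mathcal O_0$ and over $\mathcal O_1$. So condition (ii) holds with $B_0=A$ and $B_1=A_{a(1)}\cong A_a$. Therefore $A\cong A_a$.
\end{proof}

\section{Proof of Theorem \ref{t:iso}}\label{s:iso}

We use Theorem \ref{t:geom} in the following form.

\begin{lem}\label{l:path}
Let $F$ be infinite, let $L/F$ be a separable cubic field extension, and let $j_0,j_1:L\to J$ be embeddings into an Albert algebra over $F$. There is an embedding $j:L(t)\to J\otimes F(t)$ such that
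$$p(J\otimes F(t),j)\cong p(J,j_i)\quad\text{over }L((t-i)),\qquad i=0,1 .$$
\end{lem}

\begin{proof}
By Theorem \ref{t:geom}, $\Emb(L,J)$ has a nonempty open subset $U$ isomorphic to an open subset of $\Aff^{24}_F$. By (A4) we can move each $j_i$ into $U$ by an $F$-automorphism of $J$. This does not change its Peirce form.

The line through the two points gives an embedding $j$ which is regular at $t=i$ and has the value $j_i$ there. The associated idempotent is defined over $L[[t-i]]$, and its Peirce $0$-space is a direct summand of $J\otimes L[[t-i]]$. The restriction of $S$ to this summand has the nonsingular reduction $p(J,j_i)$. It is therefore isometric to the scalar extension of that reduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iso}]
Let $F$ be the base field. If $A$ is reduced, then so is $B$, and Lemma \ref{l:red} applies. Assume that $A$ is a division algebra. Then $F$ is infinite.

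{\it Step (i): a cubic subfield.} Write $B\cong A_e$. We may replace $e$ by any element of its $\Str(A)(F)$-orbit, and this orbit is Zariski dense by (A4). So we may assume that the characteristic polynomial of $e$ is separable. Then $L=F[e]$ is a separable cubic field extension of $F$. Let $\iota:L\to A$ be the inclusion and let $\phi$ be the type of $(A,\iota)$.

{\it Step (ii): a reduced algebra.} The bilinear trace form of $L/F$ is nondegenerate and not alternating. It therefore has a diagonal Gram matrix $\Gamma$. Multiplication by an element of $L$ is self-adjoint for this form. Thus the regular representation gives an embedding
$$L\to H_3(F,\Gamma)\subset H_3(C,\Gamma),$$
where $C$ is the octonion algebra with norm $\phi$. This is a cubic pair of type $\phi$. Applying Proposition \ref{p:exist} to it, we obtain a cubic pair $(J,j_0)$ of type $\phi$ with $J$ reduced and
\begin{equation}\label{e:j0}
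p(J,j_0)\cong p(A,\iota).
\end{equation}
By Lemma \ref{l:peirce}(b), $q_J\cong q_A$.

{\it Step (iii): a second embedding.} Apply Construction \ref{con:iso} with $e\in L^\times$ to both pairs in \eqref{e:j0}. By Lemma \ref{l:peirce}(c) the new pairs have isometric Peirce forms. Hence
$$q_{J_e}\cong q_{A_e}\cong q_A\cong q_J,$$
the middle isometry being the hypothesis of the theorem. Both $J_e$ and $J$ are reduced, so $J_e\cong J$ by Lemma \ref{l:red}. Composing $(j_0)_e$ with such an isomorphism gives an embedding $j_1:L\to J$ with
\begin{equation}\label{e:j1}
p(J,j_1)\cong p(A_e,\iota_e).
\end{equation}

{\it Step (iv): a family of isotopes.} Let $j$ be given by Lemma \ref{l:path}. Apply Proposition \ref{p:exist} over $F(t)$. It gives $a\in L(t)^\times$ such that the algebra $\mathcal B=(A\otimes F(t))_a$ satisfies
$$p(\mathcal B,\iota_a)\cong p(J\otimes F(t),j).$$
By Lemma \ref{l:peirce}(b), $q_{\mathcal B}\cong q_J\otimes F(t)\cong q_A\otimes F(t)$.

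By Lemma \ref{l:path}, \eqref{e:j0} and \eqref{e:j1}, the form $p(\mathcal B,\iota_a)$ is isometric to $p(A,\iota)$ over $L((t))$ and to $p(A_e,\iota_e)$ over $L((t-1))$. Proposition \ref{p:unique}, applied over $F_0$ and over $F_1$, yields
$$\mathcal B\otimes F_0\cong A\otimes F_0,\qquad \mathcal B\otimes F_1\cong A_e\otimes F_1 .$$
Now Proposition \ref{p:line} gives $A\cong A_e\cong B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:iso}]
In case (ii) the forms $q_A$ and $q_B$ become isometric over an extension of odd degree. By Springer's theorem on such extensions \cite{EKM} they are isometric, and Theorem \ref{t:iso} applies.

In case (i) choose an extension of degree $1$ or $3$ over which $A$, and hence $B$, is reduced. There the two algebras are isomorphic by (A2) and Witt cancellation. So (ii) holds.
\end{proof}

\section{Proof of Theorem \ref{t:R}}\label{s:R}

Let $A$ be an Albert algebra over a field $K$. Put
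$$G=\Aut(A),\qquad H=\Str(A)\times\SO(q_A),$$
where $\SO$ denotes the identity component of the orthogonal group. Embed $G$ diagonally in $H$.

\begin{prop}\label{p:retract}
Suppose that $K$ is infinite. There are an open subset $\Omega\subset H$ containing $G$ and a morphism $r:\Omega\to G$ whose restriction to $G$ is the identity.
\end{prop}

\begin{proof}
Let $W=H/G$ and let $\pi:H\to W$ be the projection. The variety $W$ is smooth and geometrically integral. The generic fibre of $\pi$ is a $G$-torsor over $E=K(W)$ whose induced $H$-torsor is trivial. Let $B$ be the twist of $A\otimes E$ by this torsor.

Since the induced $\Str(A)$-torsor is trivial, $B$ is isotopic to $A\otimes E$. Since the induced $\SO(q_A)$-torsor is trivial, $q_B\cong q_A\otimes E$. By Theorem \ref{t:iso}, $B\cong A\otimes E$. So $\pi$ has a section over a nonempty open subset of $W$.

The set $H(K)$ is Zariski dense in $H$. Translating by one of its elements, we obtain a section $s$ over an open neighborhood $U$ of $\pi(1)$. Multiplying $s$ on the right by an element of $G(K)$, we may assume that $s(\pi(1))=1$. Take $\Omega=\pi^{-1}(U)$ and $r(h)=s(\pi(h))^{-1}h$.
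\end{proof}

\begin{proof}[Proof of Theorem \ref{t:R}]
By (A4) it is enough to show that every $g\in G(K)$ is $R$-trivial, for all $K$ and $A$ as above. If $K$ is finite, then $G$ is split and simply connected. So $G(K)$ is generated by its root subgroups, and the assertion is clear.

Let $K$ be infinite. By the Cartan--Dieudonn\'e theorem, every element of $\SO(q_A)(K)$ is a product of an even number of reflections. A product $\tau_v\tau_w$ of two reflections is joined to $1$ by the rational map $t\mapsto\tau_v\tau_{(1-t)v+tw}$. Together with (A5), this gives a rational map $h:\Aff^1_K\dashrightarrow H$ with $h(0)=1$ and $h(1)=g$. Both values lie in the open set $\Omega$ of Proposition \ref{p:retract}. Hence $r\circ h$ is a rational map to $G$, defined at $0$ and $1$, with values $1$ and $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:retract}]
If $k$ is finite, then $G$ is split, hence rational, and $\Sigma$ is empty. Let $k$ be infinite. For a simply connected absolutely almost simple group over $k$, Sawant \cite[Theorems 1 and 3]{Sa} proves two statements. First, $R$-triviality implies retract rationality. Second, the $R$-trivial elements of $G(k)$ are dense in the product over $v\in\Sigma$ of the groups of $R$-trivial elements of $G(k_v)$. Both assertions of the corollary now follow from Theorem \ref{t:R}.
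\end{proof}

\section{Appendix: proof of Theorem \ref{t:geom}}

Put $Y=\Emb(L,J)$ and fix $j_0\in Y(F)$. Let $c_0\in J\otimes L$ be the associated primitive idempotent. Let $X$ be the projective quadric over $L$ defined by $p(J,j_0)$. It is smooth of dimension $8$ and has an $L$-point, by Lemma \ref{l:peirce}(a). So its Weil restriction $R_{L/F}X$ is $F$-rational of dimension $24$.

An embedding $j$ gives a primitive idempotent $c\in J\otimes L$. Let $z$ be its Peirce component in $(J\otimes L)_0(c_0)$. By \eqref{e:adj}, $S(z)=T(c_0,c^\#)=0$. Thus $j\mapsto[z]$ defines an $F$-morphism
$$\Phi:Y^0\to R_{L/F}X$$
on the open subscheme $Y^0\subset Y$ where the three conjugates of $z$ are nonzero. We show that $Y$ is smooth and geometrically integral, and that $\Phi$ is birational.

There is a classical picture behind this. Poncelet's problem asks for a triangle with vertices on three given lines and sides through three given points. It has two solutions, so if one is known, the other is rational. In our setting this takes the form of the linear system \eqref{e:linear} below.

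\medskip
All the assertions can be checked over an algebraic closure, so we now extend scalars. Then $J=H_3(C)$ is the algebra of hermitian $3\times3$ octonion matrices with scalar diagonal, $j_0$ is the diagonal frame, and $Y$ is the scheme of frames $(c_1,c_2,c_3)$. By (A4), $\Aut(J)$ is transitive on the closed points of $Y$, and $Y$ is irreducible of dimension $52-28=24$. It therefore suffices to prove that $\Phi$ induces an isomorphism of local rings at one point. We use the point
$$y_0=(e_2,e_3,e_1).$$
Let $\mathcal O$ be the local ring of $Y$ at $y_0$ and let $\mathfrak m$ be its maximal ideal. Write $n$ for the norm of $C$ and $\langle\ ,\ \rangle$ for its polar form. Indices are taken modulo $3$.

{\it Step (i): coordinates.} In matrix terms the adjoint is given by
\begin{equation}\label{e:mat}
(x^\#)_{ii}=x_{jj}x_{ll}-n(x_{jl}),\qquad (x^\#)_{jl}=x_{ji}x_{il}-x_{ii}x_{jl},
\end{equation}
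where $\{i,j,l\}=\{1,2,3\}$. Let $(c_1,c_2,c_3)$ be the tautological frame over $\mathcal O$. The $(i+1,i+1)$ entry of $c_i$ is a unit. Divide $c_i$ by it and call the result $M_i$. Write the row number $i+1$ of $M_i$ as $m_i$:
$$m_1=(\lambda_1,1,u_1),\qquad m_2=(u_2,\lambda_2,1),\qquad m_3=(1,u_3,\lambda_3),$$
with $\lambda_i,u_i\in C\otimes\mathfrak m$. Since $M_i^\#=0$, formula \eqref{e:mat} gives
$$(M_i)_{rs}=\overline{(m_i)_r}\,(m_i)_s,\qquad c_i=M_i/T(M_i).$$
So the $\lambda_i$ and $u_i$ determine the frame. The component of $M_i$ in $J_0(e_i)$ is the block
$$\begin{pmatrix}1&u_i\\ \bar u_i&n(u_i)\end{pmatrix}$$
in the rows and columns $i+1,i+2$. Hence, in the standard affine charts of the three quadrics, $\Phi$ is the map $(u_1,u_2,u_3)$ to $C^3=\Aff^{24}$.

{\it Step (ii): orthogonality is linear in the $\lambda_i$.} We claim that in $C\otimes\mathcal O$
\begin{equation}\label{e:linear}
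\lambda_i\bar u_{i+1}+\bar\lambda_{i+1}+u_i=0,\qquad i=1,2,3 .
\end{equation}
By cyclic symmetry it is enough to treat $i=1$. By \eqref{e:mat}, the off-diagonal entries of $x\times y$ are those of $xy+yx-T(x)y-T(y)x$. Since $c_1\times c_2=1-c_1-c_2$ and $T(c_i)=1$, the matrix $M_1M_2+M_2M_1$ has zero off-diagonal entries. Put
$$a=\bar\lambda_2,\qquad w=\lambda_1\bar u_2,\qquad \zeta=w+a+u_1 .$$
The entry $(2,3)$ gives
\begin{equation}\label{e:entry}
\zeta+(au_2)(\bar\lambda_1u_1)+n(a)u_1+n(u_1)a=0 .
\end{equation}
By alternativity, $(au_2)(\bar\lambda_1w)=n(w)a$. By the Moufang identity,
$$(au_2)(\bar\lambda_1a)=a\bar wa=\langle a,w\rangle a-n(a)w .$$
Substitute $u_1=\zeta-w-a$ in the second and third terms of \eqref{e:entry}. The equation becomes
$$\zeta+(au_2)(\bar\lambda_1\zeta)+n(a)\zeta+\big(n(u_1)-n(w+a)\big)a=0 .$$
As $w+a=\zeta-u_1$, we have $n(u_1)-n(w+a)=\langle\zeta,u_1\rangle-n(\zeta)$. Let $\mathfrak a\subset\mathcal O$ be the ideal generated by the coordinates of $\zeta$. Every term of the last equation except the first has coordinates in $\mathfrak m\mathfrak a$. Thus $\mathfrak a=\mathfrak m\mathfrak a$, and $\mathfrak a=0$ by Nakayama's lemma. This proves \eqref{e:linear}.

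{\it Step (iii): conclusion.} Regard \eqref{e:linear} as a system of $24$ linear equations for the $24$ coordinates of the $\lambda_i$. Its coefficients are polynomials in the coordinates of the $u_i$. At $u_1=u_2=u_3=0$ it reads $\bar\lambda_{i+1}=0$, so its determinant is nonzero there. By Cramer's rule the coordinates of the $\lambda_i$, and therefore those of the $c_i$, lie in the image of the local homomorphism
$$\Phi^*:\mathcal O_{\Aff^{24},0}\to\mathcal O .$$
So $\Phi^*$ is surjective. Its source is a domain of dimension $24$ and its target has dimension $24$. Hence it is an isomorphism, and Theorem \ref{t:geom} is proved. \qed

\end{document}
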